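\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\hypersetup{linkcolor=black, citecolor=black}
\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{const}[thm]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Sing}{Sing}
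\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}
\title{Kodaira--Spencer stability for singular K\"ahler fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if one fiber of a proper holomorphic map is a K\"ahler space, with arbitrary singularities, then all nearby smooth fibers are K\"ahler. This answers a question of Voisin.
\end{abstract}
\maketitle

\section{Introduction}

Kodaira and Spencer \cite[Theorem 15]{KS} prove that small deformations of a compact K\"ahler manifold are K\"ahler.
An example of Moishezon \cite{Moi} shows that this is false for singular K\"ahler spaces.
Bingener \cite[Theorem 6.3]{Bin} recovers the statement for flat deformations of a compact K\"ahler space $X_0$ such that
\[
H^2(X_0,\R)\to H^2(X_0,\cO_{X_0})
\]
is surjective,
and Namikawa \cite{Nam} deduces it when $X_0$ has rational singularities.

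\

Bingener's condition fails already for the union of four general planes in $\P^3$.
Without it, the known results on the smooth fibers near $X_0$ are cohomological.
For a semistable degeneration over a disc with projective central fiber,
Voisin \cite[Proposition 3.2]{Voi} shows that the Fr\"olicher spectral sequence of the nearby fibers degenerates.
Achinger \cite{Ach} proves Hodge symmetry in the corresponding rigid analytic setting.
Chen \cite[\S 4.3]{Chen} shows that the nearby fibers satisfy the $\partial\dbar$-lemma, and he allows a K\"ahler central fiber.
None of these properties implies the existence of a K\"ahler metric.

\

Voisin \cite[\S 3.2]{Voi} asks the following question.
Let $X$ be a complex manifold with a proper flat map to a disc, and assume that $X_0$ is projective.
Can $X_t$ be non-K\"ahler for values of $t$ arbitrarily close to $0$?
Our aim is to show that this never happens, and to do so for any K\"ahler central fiber and any base.

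\subsection{A K\"ahler criterion}

A closed real $2$-form on a complex manifold can be written as $\Omega=\omega+\rho+\ol{\rho}$ with $\omega$ of type $(1,1)$ and $\rho$ of type $(2,0)$.
We call $\Omega$ \emph{$\eps$-taming} if $\omega>0$ and $\lvert \rho\rvert_\omega\leq \eps$ everywhere.
For every $\eps>0$, a compact K\"ahler subspace of a complex manifold has a neighborhood with an $\eps$-taming form (Proposition \ref{taming.4}).

The geometry of the fibers degenerates as they approach a singular fiber,
so the elliptic estimates of Kodaira and Spencer are not uniform.
We replace them by the following criterion, whose constant depends on nothing but the dimension.

\begin{thm}[Theorem \ref{criterion.1}]
For every $n\geq 1$, there exists $\eps_n>0$ with the following property.
Let $\Omega$ be an $\eps_n$-taming form on a compact complex manifold of dimension at most $n$.
Assume that $\Omega$ is cohomologous to $\kappa+\sigma+\ol{\sigma}$,
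where $\kappa$ is a closed real $(1,1)$-form and $\sigma$ is a closed $(2,0)$-form.
Then the class of $\kappa$ contains a K\"ahler form.
\end{thm}

Streets and Tian \cite{ST} ask whether a compact complex manifold with a taming symplectic form is always K\"ahler.
Chiose \cite{Chi14} proves this in the Fujiki class $\cC$.
The criterion gives another special case, and we make no claim about the general one.
If the manifold is already known to be K\"ahler, then the conclusion is due to Li and Zhang \cite{LZ}.

The proof follows the continuity argument and the induction on subvarieties of Demailly and P\u{a}un \cite{DP}.
To produce positive currents, we combine Lamari's duality with a Monge--Amp\`ere equation as Chiose does in \cite{Chi16},
using the Cauchy--Schwarz argument of Popovici \cite{Pop}.
The forms in our continuity path are not closed.
The additional point is that their mixed volumes can still be bounded on every subvariety, with no assumption on the size of $\sigma$.

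\subsection{Stability}

Our main result is as follows.

\begin{thm}[Theorem \ref{general.1}]
Let $f\colon X\to S$ be a proper morphism of complex spaces,
and let $0$ be a point of $S$ such that $(X_0)_\red$ is K\"ahler.
Then for every $s$ in some neighborhood of $0$, the following hold.
\begin{enumerate}
\item[\textup{(1)}] If $X_s$ is a manifold, then it is K\"ahler.
\item[\textup{(2)}] The space $(X_s)_\red$ belongs to the Fujiki class $\cC$.
\end{enumerate}
\end{thm}

Moishezon's example shows that the class $\cC$ in (2) cannot be replaced by the class of K\"ahler spaces.
The examples of Campana \cite{Cam} and LeBrun--Poon \cite{LP} show that (2) fails if $X_0$ is only assumed to be in the class $\cC$.

The limit mixed Hodge structure along one disc, together with the criterion, yields one K\"ahler fiber near $X_0$.
We reach the other fibers by showing that the K\"ahler locus is open and closed among the nearby regular values.
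Hence we need neither semistable reduction nor asymptotic Hodge theory in several variables.

\subsection*{Notation and conventions}

Complex spaces are Hausdorff and second countable.
Forms are smooth unless they are called currents, and we omit the symbol $\wedge$.
A reduced compact complex space is in the class $\cC$ if it is a holomorphic image of a compact K\"ahler manifold.
For resolution of singularities of complex spaces, we refer to \cite{BM}.

\

\begin{tabular}{l|l}
$X_s$ & fiber of $X\to S$ over $s\in S$
\\
$X_\red$ & reduction of a complex space $X$
\\
$\Sing X$ & singular locus of a reduced complex space $X$
\\
$D$, $D^*$ & a disc centered at $0$, and $D-\{0\}$
\\
$\cA_X^{p,q}$ & sheaf of $(p,q)$-forms on a complex manifold $X$
\\
$\ddc$ & the operator $\sqrt{-1}\,\partial\dbar$
\\
$\lvert\rho\rvert_\omega$ & pointwise norm of $\rho$ for a Hermitian metric $\omega$
\end{tabular}

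\section{Taming forms}

Two gluing statements for potentials are recorded in \S \ref{potential}.
We apply the first one in \S \ref{taming} to construct taming forms near a K\"ahler subspace.
In \S \ref{numbers}, we fix the constant $\eps_n$ and prove the inequalities on which the rest of the paper depends.

\subsection{Potentials}
\label{potential}

In this subsection,
$M$ is a complex manifold and $\theta$ is a real $(1,1)$-form on $M$, not necessarily closed.

\begin{df}
A \emph{$\theta$-potential} on a submanifold $U$ of $M$, for example an open subset, is a smooth function $u\colon U\to \R$ such that $\theta|_U+\ddc u>0$.
We say that $\theta$ \emph{has a potential near} a compact subset $K$ if some open neighborhood of $K$ carries a $\theta$-potential.
\end{df}

For $\eta>0$, let $\rmax_\eta$ be the regularized maximum of \cite[Lemma I.5.18]{DemBook}.
It is smooth, convex, and nondecreasing in each variable, and it commutes with adding the same constant to all variables.
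Hence $\rmax_\eta$ of finitely many $\theta$-potentials is a $\theta$-potential.
A variable can be omitted from $\rmax_\eta$ wherever another variable exceeds it by at least $2\eta$.

We also use the following fact from linear algebra.
If a Hermitian form $q$ is positive definite on the kernel of a semipositive Hermitian form $q'$,
then $q+Cq'>0$ for all large $C$.

The next statement is Richberg's patching argument \cite{Ric}.

\begin{prop}
\label{potential.2}
Let $K$ be a compact subset of $M$.
Assume that every point of $K$ has an open neighborhood $U$ with a $\theta$-potential vanishing on $K\cap U$.
Then $\theta$ has a potential near $K$.
\end{prop}
\begin{proof}
Choose finitely many such potentials $u_i$ on $U_i$ and open sets $V_i\Subset V_i'\Subset U_i$ such that the $V_i$ cover $K$.
Let $\tau_i$ be a smooth function with compact support in $V_i'$ that is equal to $1$ on $V_i$.
Fix $\eta>0$ so small that every $u_i+4\eta\tau_i$ is a $\theta$-potential.
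Let $W$ be the set of $x\in \bigcup V_i$ such that $\lvert u_i(x)\rvert<\eta$ whenever $x\in \ol{V_i'}$.
This is an open neighborhood of $K$.
For $x\in W$, we set
\[
u(x):=\rmax_\eta\{u_i(x)+4\eta\tau_i(x):x\in V_i'\}.
\]
Near a point of $W\cap \partial V_i'$, the $i$th function is less than $\eta$ and some other one is greater than $3\eta$,
so the $i$th one can be omitted.
Hence $u$ is smooth, and it is a $\theta$-potential.
\end{proof}

The following is the gluing step of \cite[Proposition 3.3]{DP}, which does not need $\theta$ to be closed.

\begin{prop}
\label{potential.3}
Let $Z\subset V$ be compact analytic subsets of $M$ such that $V-Z$ is smooth.
Assume that $\theta$ has a potential near $Z$,
and that $V-Z$ carries a $\theta$-potential $\varphi$ tending to $-\infty$ along $Z$.
Then $\theta$ has a potential near $V$.
\end{prop}
\begin{proof}
Choose a relatively compact open neighborhood $W$ of $Z$ and a $\theta$-potential $u$ near $\ol{W}$.
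After subtracting a constant from $u$, we have $\varphi>u+2$ on $V\cap \partial W$.
Then choose an open set $W'$ with $Z\subset W'\Subset W$ such that $\varphi<u-2$ on $V\cap \partial W'$.

Extend $\varphi$ to a smooth function on $M-Z$.
Patch the sums of squared absolute values of local equations of $V-Z$ with a partition of unity.
This gives a function $q$ such that, at every point of $V-Z$, the form $\ddc q$ is semipositive with kernel the tangent space of $V-Z$.
For large $C$, the function $\varphi':=\varphi+Cq$ is a $\theta$-potential near the compact set $V-W'$, and it agrees with $\varphi$ on $V-Z$.
The function equal to $u$ on $W'$, to $\rmax_1(u,\varphi')$ on $\ol{W}-W'$, and to $\varphi'$ outside $\ol{W}$ is a $\theta$-potential near $V$.
\end{proof}

\subsection{Taming forms near a K\"ahler subspace}
\label{taming}

\begin{df}
A reduced compact complex space $Y$ is \emph{K\"ahler} if there exist an open covering $\{Y_i\}$ and functions $\varphi_i\colon Y_i\to \R$ with the following properties:
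\begin{itemize}
\item Locally, $\varphi_i$ is the restriction of a smooth strictly plurisubharmonic function under an embedding into an open subset of some $\C^r$.
\item Locally on $Y_i\cap Y_j$, the function $\varphi_i-\varphi_j$ is the real part of a holomorphic function.
\end{itemize}
\end{df}

Reduced projective spaces, in the sense of closed analytic subsets of some $\P^r$, are K\"ahler.
More generally, we have the following result, see \cite[Lemma 4.4]{Fuj} and \cite[\S II.1.3]{Var}.

\begin{prop}
\label{taming.2}
Let $Y'\to Y$ be a morphism of compact complex spaces that is a finite composite of projective morphisms, for example of closed immersions, finite morphisms, and base changes of blow-ups.
If $Y_\red$ is K\"ahler, then so is $Y'_\red$.
\end{prop}

\begin{const}
\label{taming.3}
Let $Y$ be a compact analytic subset of a complex manifold $X$ with ideal sheaf $\cI$, and assume that $Y$ is K\"ahler.
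We construct a closed real $2$-form $\Omega'$ near $Y$.
All functions and forms below are germs along subsets of $Y$,
i.e., sections of the topological restrictions to $Y$ of sheaves on $X$.

Locally, pull back the strictly plurisubharmonic function defining $\varphi_i$ along a holomorphic extension to $X$ of the embedding,
and add the sum of the squared absolute values of generators of $\cI$.
This extends $\varphi_i$ to a strictly plurisubharmonic germ on $X$.
After refining the covering, we may therefore assume that it is finite,
that $\varphi_i$ is such a germ along $Y_i$,
and that there are holomorphic germs $f_{ij}=-f_{ji}$ along $Y_i\cap Y_j$ with
\[
\varphi_i-\varphi_j=2\Re f_{ij}
\quad\text{at every point of }Y_i\cap Y_j.
\]
The restriction of $f_{ij}+f_{jk}+f_{ki}$ to $Y$ has real part $0$, so it is locally constant.
Hence we can write
\[
f_{ij}+f_{jk}+f_{ki}=c_{ijk}+h_{ijk},
\]
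where $c_{ijk}$ is locally constant and purely imaginary, and $h_{ijk}$ is a section of $\cI$.
Both $c$ and $h$ are alternating \v{C}ech cocycles.

Let $\{\tau_i\}$ be a smooth partition of unity subordinate to the covering, and set
\[
F_{ij}:=f_{ij}-\sum_k \tau_k h_{ijk}.
\]
The cocycle condition for $h$ gives $F_{ij}+F_{jk}+F_{ki}=c_{ijk}$.
It follows that $\Re F_{ij}$ and $\dbar F_{ij}$ are cocycles, and the second one takes values in $\cI\cA_X^{0,1}$.
We set
\[
\psi_i:=\sum_k\tau_k(\varphi_k+2\Re F_{ik}),
\quad
\beta_i:=\sum_k \tau_k\dbar F_{ik}.
\]
Then $\psi_i-\psi_j=2\Re F_{ij}$ and $\beta_i-\beta_j=\dbar F_{ij}$.
Furthermore, $\psi_i-\varphi_i$ vanishes on $Y_i$, and $\beta_i$ is a section of $\cI\cA_X^{0,1}$.
The real $1$-forms $\lambda_i:=\Im(\partial \psi_i+2\beta_i)$ satisfy
\[
\lambda_i-\lambda_j
=
\Im\big(dF_{ij}+\dbar F_{ij}+\ol{\dbar F_{ij}}\big)
=
d\Im F_{ij}.
\]
Hence the forms
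\begin{equation}
\label{taming.3.1}
d\lambda_i=\ddc \psi_i+2\Im d\beta_i
\end{equation}
glue to a germ along $Y$.
Since $Y$ is compact, this germ is represented by a closed real $2$-form $\Omega'$ on an open neighborhood of $Y$.
\end{const}

\begin{prop}
\label{taming.4}
Let $Y$ be a compact K\"ahler analytic subset of a complex manifold $X$.
Then for every $\eps>0$, some open neighborhood of $Y$ carries an $\eps$-taming form.
\end{prop}
\begin{proof}
Consider the form $\Omega'$ in Construction \ref{taming.3}.
By \eqref{taming.3.1}, its $(0,2)$-part is $-\sqrt{-1}\,\dbar\beta_i$.
This is a section of $\cI\cA_X^{0,2}$, so it vanishes at every point of $Y$.
The $(1,1)$-part of $\Omega'$ is $\theta:=\ddc\psi_i+2\Im\partial\beta_i$.

Let $y$ be a point of $Y_i$, and let $g_1,\ldots,g_r$ generate $\cI$ near $y$.
Write $\beta_i=\sum g_l\xi_l$ with $(0,1)$-forms $\xi_l$.
At $y$, we have $\partial\beta_i=\sum dg_l\,\xi_l$,
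and this form vanishes on the common kernel of the $dg_l$.
Hence
\[
\theta+\ddc(\varphi_i-\psi_i)=\ddc\varphi_i+2\Im\partial\beta_i
\]
is positive on that kernel.
For large $C$, the function $\varphi_i-\psi_i+C\sum \lvert g_l\rvert^2$ is a $\theta$-potential near $y$, and it vanishes on $Y$.

Proposition \ref{potential.2} yields a $\theta$-potential $u$ near $Y$.
The closed form $\Omega'+\ddc u$ has positive $(1,1)$-part, and its $(2,0)$-part vanishes at every point of $Y$.
It is $\eps$-taming on a smaller neighborhood by continuity.
\end{proof}

Note that the restriction of an $\eps$-taming form to a complex submanifold is $\eps$-taming.

\subsection{Intersection numbers}
\label{numbers}

The first two statements concern forms at a point of a complex manifold of dimension $p$.
The positivity in the first one is well known for powers of a taming form, see for example \cite{DiP}.

\begin{lem}
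\label{numbers.1}
Let $\sigma$ and $\rho$ be $(2,0)$-forms, and suppose $0\leq 2j\leq p$.
For $1\leq l\leq p-2j$, let $a_l$ be a semipositive $(1,1)$-form, and let $\lambda_l\geq 0$.
Then
\[
(\sigma\ol{\sigma})^j\prod_l \big(a_l+\lambda_l(\rho+\ol{\rho})\big)
\geq
(\sigma\ol{\sigma})^j\prod_l a_l
\geq 0.
\]
\end{lem}
\begin{proof}
Expand the left-hand side.
A nonzero term contains $\rho$ and $\ol{\rho}$ equally often.
Hence it is a nonnegative multiple of $\tau\ol{\tau}$ times a product of forms $a_l$,
where $\tau=\sigma^j\rho^m$ has type $(q,0)$ with $q$ even.
Such a term is nonnegative since $(\sqrt{-1})^{q^2}=1$, see \cite[\S III.1]{DemBook}.
\end{proof}

\begin{lem}
\label{numbers.2}
For every $n\geq 1$, there exists $\eps_n>0$ with the following property.
Suppose $1\leq p\leq n$.
Let $\omega>0$ and $\chi\geq 0$ be $(1,1)$-forms, let $\rho$ be a $(2,0)$-form with $\lvert\rho\rvert_\omega\leq \eps_n$, and let $\lambda\geq 0$.
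Then
\[
\big(\chi+\lambda(\rho+\ol{\rho})\big)^p
\leq
\chi^p+\frac{1}{12n}\sum_{k=0}^{p-1}\lambda^{p-k}\chi^k\omega^{p-k}.
\]
\end{lem}
\begin{proof}
The left-hand side is
\[
\chi^p+\sum_{0<2j\leq p}\frac{p!}{j!\,j!\,(p-2j)!}\lambda^{2j}\chi^{p-2j}(\rho\ol{\rho})^j.
\]
Diagonalize $\chi$ in an $\omega$-orthonormal frame.
After division by $\omega^p$, both $\chi^{p-2j}(\rho\ol{\rho})^j$ and $\chi^{p-2j}\omega^{2j}$ are linear combinations of the squarefree monomials of degree $p-2j$ in the eigenvalues of $\chi$.
The coefficients of the first are at most $C\lvert\rho\rvert_\omega^{2j}$, where $C$ depends only on $n$.
The coefficients of the second are all equal to a positive number depending only on $p$ and $j$.
Hence any sufficiently small $\eps_n$ works.
\end{proof}

We fix such a number $\eps_n$ for every $n$.

\begin{df}
Let $\Omega$ be a closed real $2$-form on a compact complex manifold.
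A \emph{splitting} of $\Omega$ is a pair $(\kappa,\sigma)$ of a closed real $(1,1)$-form $\kappa$ and a closed $(2,0)$-form $\sigma$ such that $\Omega-\kappa-\sigma-\ol{\sigma}$ is exact.
\end{df}

No positivity of $\kappa$ is assumed in the following.

\begin{prop}
\label{numbers.4}
Let $\Omega=\omega+\rho+\ol{\rho}$ be a closed real $2$-form with $\omega\geq 0$ on a compact complex manifold of pure dimension $p$,
and let $(\kappa,\sigma)$ be a splitting of $\Omega$.
Then
\[
\int\omega^p\leq \int \kappa^k\Omega^{p-k}\leq \int\Omega^p
\]
for $0\leq k\leq p$.
If $p\geq 2$, then we also have $\int\sigma\ol{\sigma}\omega^{p-2}\leq \int\Omega^p$.
\end{prop}
\begin{proof}
For $0\leq 2j\leq p$, we set $\nu_j:=\int(\sigma\ol{\sigma})^j\kappa^{p-2j}$.
Since $\sigma$ is closed, we can replace $\kappa$ in this integral by the cohomologous form
\[
\Omega-\sigma-\ol{\sigma}=\omega+(\rho-\sigma)+\ol{(\rho-\sigma)}.
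\]
Lemma \ref{numbers.1} then gives
\begin{equation}
\label{numbers.4.1}
\nu_j\geq \int(\sigma\ol{\sigma})^j\omega^{p-2j}\geq 0.
\end{equation}
On the other hand, replacing $\Omega$ by $\kappa+\sigma+\ol{\sigma}$ gives
\[
\int\kappa^{p-m}\Omega^m
=
\sum_{0\leq 2j\leq m}\frac{m!}{j!\,j!\,(m-2j)!}\,\nu_j
\]
for $0\leq m\leq p$.
The right-hand side is nondecreasing in $m$, it is equal to $\nu_0$ for $m=0$, and it is at least $\nu_1$ for $m\geq 2$.
Use \eqref{numbers.4.1} for $j=0,1$ to conclude.
\end{proof}

\section{The K\"ahler criterion}

In this section,
$M$ is a connected compact complex manifold of dimension at most $n$,
$\Omega=\omega+\rho+\ol{\rho}$ is an $\eps_n$-taming form on $M$,
and $(\kappa,\sigma)$ is a splitting of $\Omega$.
We set
\[
\theta_s:=\kappa+s\omega,
\quad
I:=\{s\geq 0:\text{$M$ carries a $\theta_s$-potential}\}.
\]
The set $I$ is nonempty and open in $[0,\infty)$, and $s\in I$ implies $[s,\infty)\subset I$.
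We set $s_0:=\inf I$.

Our goal is to show $s_0\in I$, which forces $s_0=0$.
The analytic results that we need are stated in \S \ref{tools}.
In \S \ref{sub}, we construct a $\theta_{s_0}$-potential on a dense open subset of every subvariety of $M$.
These potentials are glued in \S \ref{criterion}.

\subsection{Analytic results}
\label{tools}

A Hermitian metric $\gamma$ on a complex manifold of dimension $p$ is \emph{Gauduchon} if $\ddc(\gamma^{p-1})=0$.
A function is \emph{quasi-plurisubharmonic} if it is locally the sum of a smooth function and a locally integrable plurisubharmonic function.
Such a function on a compact manifold is bounded above.

\begin{thm}
\label{tools.1}
Let $N$ be a connected compact complex manifold of dimension $p\geq 1$ with a Hermitian metric $\eta$,
and let $\theta$ be a real $(1,1)$-form on $N$.
\begin{enumerate}
\item[\textup{(1)}]
For every positive volume form $dV$,
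there exist a smooth function $w$ and a constant $A>0$ such that $\eta+\ddc w>0$ and $(\eta+\ddc w)^p=A\,dV$.
\item[\textup{(2)}]
If $\int\theta\gamma^{p-1}\geq 0$ for every Gauduchon metric $\gamma$,
then there exists a quasi-plurisubharmonic function $\varphi$ such that $\theta+\ddc\varphi\geq 0$ as currents.
\item[\textup{(3)}]
If $\theta+\ddc\varphi\geq \eta$ for a quasi-plurisubharmonic function $\varphi$,
then $\theta+\ddc\varphi'\geq \eta/2$ for a quasi-plurisubharmonic function $\varphi'$ that is smooth outside a proper analytic subset.
\item[\textup{(4)}]
For every proper analytic subset $Z$,
there exist a smooth function $\psi_Z$ on $N-Z$ tending to $-\infty$ along $Z$ and a constant $C$ such that $\ddc\psi_Z\geq -C\eta$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) is the theorem of Tosatti and Weinkove \cite[Corollary 1]{TW}, and it is the Poisson equation if $p=1$.
(2) is due to Lamari \cite[Lemme 3.3]{Lam}.
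(3) and (4) are due to Demailly, see \cite[Proposition 3.7]{Dem92} and \cite[Proposition 1.4]{Dem82}.
\end{proof}

\subsection{Potentials on subvarieties}
\label{sub}

In this subsection,
$V$ is an irreducible analytic subset of $M$ of dimension $p\geq 1$.
We allow $V=M$.

\begin{const}
\label{sub.1}
Let $\pi\colon M'\to M$ be a composite of blow-ups with smooth centers lying over $\Sing V$ such that the strict transform $N$ of $V$ is smooth.
There exist a closed real $(1,1)$-form $e$ on $M'$ and a quasi-plurisubharmonic function $\psi$, smooth outside the exceptional divisors, with the following properties:
\begin{itemize}
\item We have $\ddc\psi\geq e$.
\item For every Hermitian metric $\eta$ on $M$, we have $\pi^*\eta+\delta e>0$ for all sufficiently small $\delta>0$.
\end{itemize}
Indeed, for one blow-up with exceptional divisor $E$,
let $e$ be the curvature form of a metric on $\cO(-E)$ that is positive along the fibers of $\pi|_E$.
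Let $\psi$ be the logarithm of the squared dual norm of the canonical section of $\cO(E)$.
In general, add the pullbacks of these data with successively smaller positive coefficients, as in \cite[Lemma 3.5]{DP}.

We pull back all forms and functions on $M$ and $M'$ to $N$ without changing their names.
Then $\omega\geq 0$ on $N$, and $(\kappa,\sigma)$ is a splitting of $\Omega$ on $N$.
On the dense open subset of $N$ lying over $V-\Sing V$, we have $\omega>0$ and $\lvert\rho\rvert_\omega\leq\eps_n$.
By continuity, the inequality in Lemma \ref{numbers.2} holds on all of $N$ for every smooth form $\chi\geq 0$.
\end{const}

\begin{prop}
\label{sub.2}
For every Gauduchon metric $\gamma$ on $N$, we have
\[
\int_N\theta_{s_0}\gamma^{p-1}\geq \frac{1}{12p}\int_N\omega\gamma^{p-1}.
\]
\end{prop}
\begin{proof}
All integrals are over $N$.
We set $v:=\int\omega^p>0$.
Lemma \ref{numbers.2} with $\chi=\omega$ and $\lambda=1$ gives $\int\Omega^p\leq 2v$.
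Fix $s>s_0$ and a $\theta_s$-potential $u$ on $M$.
Proposition \ref{numbers.4} and the binomial formula show
\[
(1+s)^kv\leq \int(\kappa+s\Omega)^k\Omega^{p-k}\leq 2(1+s)^kv
\]
for $0\leq k\leq p$.
For $\delta>0$, we set
\[
\Theta:=\kappa+s\Omega+\delta e,
\quad
\omega':=\omega+\delta e.
\]
If $\delta$ is sufficiently small,
then $\omega'$ and $\theta_s+\ddc u+\delta e$ are Hermitian metrics on $N$, and we have
\begin{equation}
\label{sub.2.1}
\begin{gathered}
\int\Theta^p\geq \frac{1}{2}(1+s)^pv,
\quad
\int\Theta^{p-1}(\Omega+\delta e)\leq 3(1+s)^{p-1}v,
\\
\int\Theta^k\Omega^{p-k}\leq 3(1+s)^kv
\quad\text{for }0\leq k\leq p.
\end{gathered}
\end{equation}

By Theorem \ref{tools.1}(1), there exist a smooth function $w$ on $N$ and $A>0$ such that
\begin{equation}
\label{sub.2.2}
\chi:=\theta_s+\delta e+\ddc w>0,
\quad
\chi^p=A\,\omega'\gamma^{p-1}.
\end{equation}
Observe that
\[
\chi+s(\rho+\ol{\rho})=\Theta+\ddc w
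\]
is closed and cohomologous to $\Theta$.
Hence Lemma \ref{numbers.1} and \eqref{sub.2.1} yield
\begin{equation}
\label{sub.2.3}
\int\chi^k\omega^{p-k}\leq 3(1+s)^kv,
\quad
\int\chi^{p-1}\omega'\leq 3(1+s)^{p-1}v.
\end{equation}
Combine this with Lemma \ref{numbers.2} for $\lambda=s$ to obtain
\begin{equation}
\label{sub.2.4}
\int\chi^p
\geq
\int\Theta^p-\frac{1}{12n}\sum_{k=0}^{p-1}3s^{p-k}(1+s)^kv
\geq
\frac{1}{4}(1+s)^pv.
\end{equation}

We now argue as in \cite{Pop}.
Diagonalizing $\chi$ with respect to $\gamma$ shows
$(\operatorname{tr}_\gamma\chi)(\operatorname{tr}_\chi\omega')\geq \operatorname{tr}_\gamma\omega'$.
By \eqref{sub.2.2}, this can be written as
\[
\frac{\chi\gamma^{p-1}}{\gamma^p}\cdot\frac{\chi^{p-1}\omega'}{\gamma^p}
\geq
\frac{1}{p}\cdot\frac{\chi^p}{\gamma^p}\cdot\frac{\omega'\gamma^{p-1}}{\gamma^p}
=
\frac{A}{p}\Big(\frac{\omega'\gamma^{p-1}}{\gamma^p}\Big)^2.
\]
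The Cauchy--Schwarz inequality gives
\[
\int\chi\gamma^{p-1}\cdot\int\chi^{p-1}\omega'
\geq
\frac{A}{p}\Big(\int\omega'\gamma^{p-1}\Big)^2
=
\frac{1}{p}\int\chi^p\cdot\int\omega'\gamma^{p-1}.
\]
Since $\gamma$ is Gauduchon, the term $\ddc w$ does not contribute to $\int\chi\gamma^{p-1}$.
Together with \eqref{sub.2.3} and \eqref{sub.2.4}, we deduce
\[
\int(\theta_s+\delta e)\gamma^{p-1}
\geq
\frac{1+s}{12p}\int(\omega+\delta e)\gamma^{p-1}.
\]
To finish the proof, let $\delta$ tend to $0$ and then let $s$ tend to $s_0$.
\end{proof}

\begin{prop}
\label{sub.3}
There exist a proper analytic subset $Z$ of $V$ containing $\Sing V$, a constant $c>0$, and a smooth function $\varphi$ on $V-Z$ that is bounded above and satisfies
\[
\theta_{s_0}+\ddc\varphi\geq c\,\omega
\quad\text{on }V-Z.
\]
\end{prop}
\begin{proof}
By Proposition \ref{sub.2} and Theorem \ref{tools.1}(2),
there is a quasi-plurisubharmonic function $\varphi_1$ on $N$ with $\theta_{s_0}+\ddc\varphi_1\geq \omega/(12p)$.
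For small $\delta>0$, the form $\eta:=\omega/(12p)+\delta e$ is a Hermitian metric on $N$, and
\[
\theta_{s_0}+\ddc(\varphi_1+\delta\psi)\geq \eta.
\]
Theorem \ref{tools.1}(3) yields a quasi-plurisubharmonic function $\varphi$ that is smooth outside a proper analytic subset $Z'$ of $N$ and satisfies $\theta_{s_0}+\ddc\varphi\geq \eta/2$.
Choose $c>0$ with $\eta/2\geq c\,\omega$, and set $Z:=\pi(Z')\cup\Sing V$.
Since $N\to V$ is an isomorphism over $V-Z$, we can regard $\varphi$ as a function on $V-Z$.
\end{proof}

\subsection{Proof of the criterion}
\label{criterion}

\begin{thm}
\label{criterion.1}
Let $\Omega$ be an $\eps_n$-taming form on a compact complex manifold $M$ of dimension at most $n$,
and let $(\kappa,\sigma)$ be a splitting of $\Omega$.
Then $\kappa+\ddc u$ is a K\"ahler form for some smooth function $u$.
\end{thm}
\begin{proof}
We may assume that $M$ is connected.
We show by induction on $p:=\dim V$ that $\theta_{s_0}$ has a potential near every analytic subset $V$ of $M$.
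If $V$ is finite, then use a large multiple of $\lvert z\rvert^2$ in local coordinates.

Assume $p\geq 1$.
Apply Proposition \ref{sub.3} to the $p$-dimensional irreducible components $V_a$ of $V$ to obtain subsets $Z_a$ and functions $\varphi_a$.
Let $Z$ be the union of $\Sing V$, the sets $Z_a$, and the components of $V$ of smaller dimension.
Since $\dim Z<p$, the form $\theta_{s_0}$ has a potential near $Z$ by induction.
The manifold $V-Z$ is the disjoint union of the $V_a-Z$.
Let $\psi_Z$ be the function on $M-Z$ given by Theorem \ref{tools.1}(4).
For small $\delta>0$, the functions $\varphi_a+\delta\psi_Z$ define a $\theta_{s_0}$-potential on $V-Z$.
It tends to $-\infty$ along $Z$ because the $\varphi_a$ are bounded above.
Proposition \ref{potential.3} completes the induction.

The case $V=M$ shows $s_0\in I$.
Since $I$ is open in $[0,\infty)$, we have $s_0=0$.
Hence $M$ carries a $\kappa$-potential.
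\end{proof}

\section{Stability}

We treat maps between manifolds in \S \ref{smooth}.
The Hodge theoretic input for this is proved in Appendix \ref{hodge}.
In \S \ref{general}, we pass to arbitrary complex spaces by resolution of singularities and induction on the dimension of the base.

\subsection{Maps between manifolds}
\label{smooth}

In this subsection,
$f\colon X\to S$ is a proper surjective holomorphic map of connected complex manifolds,
and $0$ is a point of $S$ such that $(X_0)_\red$ is K\"ahler.
We fix $n\geq \max(\dim X,1)$.

The set $\Delta$ of critical values of $f$ is a nowhere dense analytic subset by the theorems of Remmert and Sard.
By Proposition \ref{taming.4} and the properness of $f$,
there exist a coordinate ball $U$ centered at $0$ and an $\eps_n$-taming form $\Omega=\omega+\rho+\ol{\rho}$ on $f^{-1}(U)$.
We set
\[
K:=\{s\in U-\Delta:X_s\text{ is K\"ahler}\}.
\]
A point $s\in U-\Delta$ belongs to $K$ if and only if $\Omega|_{X_s}$ has a splitting.
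One direction is the Hodge decomposition, and the other is Theorem \ref{criterion.1}.

\begin{prop}
\label{smooth.1}
The set $K$ is nonempty.
\end{prop}
\begin{proof}
If $0\notin\Delta$, then $0\in K$.
Otherwise, choose a small linear disc $D\subset U$ with $D\cap\Delta=\{0\}$.
Let $Z$ be the closure of $f^{-1}(D^*)$, which is an analytic subset of $f^{-1}(D)$.

Apply semistable reduction \cite[Chapter II]{KKMS} to $Z\to D$.
After shrinking $D$, making a base change $t\mapsto t^m$, and performing finitely many normalizations and blow-ups supported in the central fiber,
we obtain a semistable degeneration $Y\to D$ in the sense of Appendix \ref{hodge} with $Y_t\simeq X_{t^m}$ for $t\neq 0$.
The space $Y_0$ is K\"ahler by Proposition \ref{taming.2}.
Proposition \ref{hodge.2} yields $t\neq 0$ such that every closed real $2$-form on $X_{t^m}$ has a splitting.
Hence $t^m\in K$.
\end{proof}

\begin{prop}
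\label{smooth.2}
The set $K$ is closed in $U-\Delta$.
\end{prop}
\begin{proof}
We set $p:=\dim X-\dim S$.
The claim is trivial if $p\leq 1$, so assume $p\geq 2$.
Let $s_j$ be a sequence in $K$ converging to $s\in U-\Delta$.
By Theorem \ref{criterion.1}, the form $\Omega|_{X_{s_j}}$ has a splitting $(\kappa_j,\sigma_j)$ such that $\kappa_j$ is a K\"ahler form.
Lemma \ref{numbers.1} and Proposition \ref{numbers.4} give
\begin{equation}
\label{smooth.2.1}
\int\kappa_j\omega^{p-1}
\leq
\int\kappa_j\Omega^{p-1}
\leq
\int\Omega^p,
\quad
\int\sigma_j\ol{\sigma_j}\omega^{p-2}
\leq
\int\Omega^p,
\end{equation}
where the integrals are over $X_{s_j}$.

Use a differentiable trivialization of $f$ over a ball around $s$ to identify $X_{s_j}$ with $X_s$ for large $j$.
The complex structures and the metrics $\omega|_{X_{s_j}}$ converge smoothly to those of $X_s$.
Since $\Omega$ is closed on $f^{-1}(U)$, the class of $\Omega|_{X_{s_j}}$ is equal to the class of $\Omega|_{X_s}$.
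In particular, the right-hand sides in \eqref{smooth.2.1} do not depend on $j$.
Hence the positive forms $\kappa_j$ are bounded in $L^1$, and the forms $\sigma_j$ are bounded in $L^2$.

After passing to a subsequence, $\kappa_j$ and $\sigma_j$ converge weakly to closed currents $T$ and $\sigma$.
The projections onto the types converge uniformly,
so $T$ is a positive $(1,1)$-current and $\sigma$ is a $(2,0)$-current on $X_s$.
Furthermore, $T+\sigma+\ol{\sigma}$ is cohomologous to $\Omega|_{X_s}$.
Since $\dbar\sigma=0$, the current $\sigma$ is a holomorphic form.
Patching local potentials of $T$ with a partition of unity shows that $T$ is cohomologous to a smooth closed real $(1,1)$-form $\kappa$.
Then $(\kappa,\sigma)$ is a splitting of $\Omega|_{X_s}$, so $s\in K$.
\end{proof}

\begin{prop}
\label{smooth.3}
The fiber $X_s$ is K\"ahler for every $s\in U-\Delta$.
\end{prop}
\begin{proof}
The set $K$ is open by \cite[Theorem 15]{KS}, and $U-\Delta$ is connected.
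Propositions \ref{smooth.1} and \ref{smooth.2} finish the proof.
\end{proof}

\subsection{Arbitrary proper morphisms}
\label{general}

\begin{thm}
\label{general.1}
Let $f\colon X\to S$ be a proper morphism of complex spaces,
and let $0$ be a point of $S$ such that $(X_0)_\red$ is K\"ahler.
Then for every $s$ in some neighborhood of $0$, the following hold.
\begin{enumerate}
\item[\textup{(1)}] If $X_s$ is a manifold, then it is K\"ahler.
\item[\textup{(2)}] The space $(X_s)_\red$ belongs to the class $\cC$.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on the dimension of $S$ at $0$.
A base change to a closed subspace of $S$ does not change the fibers, and only finitely many irreducible components of $S$ meet a small neighborhood of $0$.
Hence we may assume that $S$ is reduced and irreducible.

Choose resolutions of singularities
\[
g\colon S'\to S,
\quad
X'\to (X\times_S S')_\red
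\]
that are isomorphisms over the smooth loci and are finite composites of blow-ups over every relatively compact open subset.
Let $f'\colon X'\to S'$ be the induced proper map.
For every $s'\in g^{-1}(0)$, the space $(X'_{s'})_\red$ is K\"ahler by Proposition \ref{taming.2}.
Apply Proposition \ref{smooth.3} at each such $s'$ to each of the finitely many connected components of $X'$ that map onto $S'$.
The other components do not meet the fibers over the regular values of $f'$.
Since $g$ is proper, we obtain a neighborhood $U$ of $0$ such that the fiber of $f'$ over every regular value in $g^{-1}(U)$ is a compact K\"ahler manifold.

Let $T$ be the union of $\Sing S$, the image under $g$ of the critical values of $f'$, and the image under $f$ of the set where $f$ is not flat.
This is a nowhere dense analytic subset of $S$.
For the third set, this follows from Frisch's generic flatness theorem \cite{Fri} and the properness of $f$.

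Suppose $s\in U-T$, and regard $s$ as a point of $S'$.
The compact K\"ahler manifold $X'_s$ maps onto $X_s$, which shows (2).
If $X_s$ is a manifold, then $X$ is smooth along $X_s$ since $f$ is flat there and $S$ is smooth at $s$.
In this case we have $X'_s\simeq X_s$, which shows (1).

If $0\notin T$, which holds when $\dim S=0$, then we are done.
Otherwise, apply the induction hypothesis to $X\times_S T\to T$.
\end{proof}

In particular, the question in \cite[\S 3.2]{Voi} has the following answer.

\begin{cor}
Let $X$ be a complex manifold, and let $X\to D$ be a proper flat holomorphic map such that $X_0$ is projective.
Then $X_t$ is a K\"ahler manifold for all sufficiently small $t\neq 0$.
If such an $X_t$ is Moishezon or satisfies $H^2(X_t,\cO_{X_t})=0$, then it is projective.
\end{cor}
\begin{proof}
The critical values are discrete, so $X_t$ is a manifold for small $t\neq 0$.
It is K\"ahler by Theorem \ref{general.1}.
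The last claim follows from the projectivity criteria of Moishezon and Kodaira.
\end{proof}

\appendix

\section{Hodge decomposition near a semistable fiber}
\label{hodge}

A \emph{semistable degeneration} is a proper holomorphic map $g\colon Y\to D$ from a complex manifold such that $g$ is a submersion over $D^*$ and $Y_0$ is a reduced simple normal crossing divisor.
Proposition \ref{hodge.2} below is a consequence of Chen's $\partial\dbar$-lemma \cite[\S 4.3]{Chen}.
We include a derivation of the part that we use from the theory of limit mixed Hodge structures.

\subsection{The limit mixed Hodge structure}

Let $H$ be the real cohomology in degree $2$ of the pullback of $Y$ to the universal cover of $D^*$,
whose coordinate $z$ satisfies $t=e^{2\pi\sqrt{-1}z}$.
The monodromy on $H$ is unipotent, and we write $N$ for its logarithm.
Let $F_z$ be the filtration on $H_\C\simeq H^2(Y_t,\C)$ such that $F_z^q$ consists of the classes of closed forms whose components have type $(a,b)$ with $a\geq q$.

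\begin{thm}
\label{hodge.1}
Assume that some class in $H^2(Y_0,\R)$ restricts to a K\"ahler class on every irreducible component of $Y_0$.
Then the following hold after shrinking $D$.
\begin{enumerate}
\item[\textup{(1)}] We have $F_z=e^{zN}F(t)$ for a filtration $F(t)$ depending holomorphically on $t\in D$.
\item[\textup{(2)}] Let $W$ be the weight filtration of $N$ centered at $2$.
Then $(H,W,F(0))$ is a real mixed Hodge structure, and $N$ has type $(-1,-1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Steenbrink \cite{Ste} constructs the limit mixed Hodge structure and extends the Hodge bundles to subbundles of the canonical extension.
Its weight filtration is that of $N$ by Saito \cite[\S 4.2]{Sai} and Guill\'en--Navarro Aznar \cite{GN}.
These arguments use Hodge theory only on the strata of $Y_0$, see \cite[\S\S 11.2, 11.3]{PS} and \cite{Chen}.
\end{proof}

\subsection{Splittings on the nearby fibers}

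\begin{prop}
\label{hodge.2}
Let $Y\to D$ be a semistable degeneration such that $Y_0$ is K\"ahler.
Then for all sufficiently small real $t>0$, every closed real $2$-form on $Y_t$ has a splitting.
\end{prop}
\begin{proof}
The closed form in the proof of Proposition \ref{taming.4} restricts to a K\"ahler form on every component of $Y_0$.
Hence Theorem \ref{hodge.1} applies.

Choose a real grading $H=\bigoplus H_l$ that splits $W$, and use it to identify $H$ with $\gr^WH$.
Let $N_0$ and $F_0$ be the operator and the filtration induced by $N$ and $F(0)$ on $\gr^WH$.
For $y>0$, let $a_y$ act on $H_l$ by $y^{l/2}$, and set $z:=\sqrt{-1}\,y$, so that $t=e^{-2\pi y}$.
As $y\to\infty$, we have
\[
a_y(yN)a_y^{-1}\to N_0,
\quad
a_yF(0)\to F_0.
\]
Write $F(t)=b(t)F(0)$ with $b(t)=1+O(t)$ in $\mathrm{GL}(H_\C)$.
Since $a_y^{\pm 1}$ grows at most polynomially in $y$, we have $a_yb(t)a_y^{-1}\to 1$.
It follows that
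\[
a_yF_z\to e^{\sqrt{-1}N_0}F_0.
\]

By the Lefschetz decomposition for $N_0$,
the triple $(\gr^WH,F_0,N_0)$ is a direct sum of objects $P\otimes\operatorname{Sym}^rE$.
Here $P$ is a pure Hodge structure of weight $2-r$,
and $E$ has a real basis $e_1$, $e_0=N_0e_1$ of types $(1,1)$ and $(0,0)$.
The line spanned by $e_1+\sqrt{-1}\,e_0$ defines a pure Hodge structure of weight $1$ on $E$.
Hence $e^{\sqrt{-1}N_0}F_0$ defines a pure Hodge structure of weight $2$ on $H$.
Purity is an open condition and $a_y$ is real,
so $F_z$ defines a pure Hodge structure of weight $2$ for all large $y$.

For such $y$, every real class is of the form $c+[\sigma]+[\ol{\sigma}]$,
where $\sigma$ is a closed $(2,0)$-form on $Y_t$ and $c$ is a real class in $F_z^1$.
Represent $c$ by a closed form $\xi$ with no $(0,2)$-part.
Since $c$ is real, we have $\xi-\ol{\xi}=d(\zeta^{1,0}+\zeta^{0,1})$ for some $1$-form $\zeta$.
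The form
\[
\xi-d\zeta^{1,0}=\ol{\xi}+d\zeta^{0,1}
\]
has neither a $(0,2)$-part nor a $(2,0)$-part.
Its real part is a closed real $(1,1)$-form $\kappa$ representing $c$, and $(\kappa,\sigma)$ is the required splitting.
\end{proof}

\end{document}
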